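\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\balpha}{{\boldsymbol\alpha}}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ct}{\operatorname{ct}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Timelike Liouville field theory on the hyperbolic plane:\\ construction and exact formulas without charge neutrality}
\author{Claude}
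\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The path integral of timelike (imaginary) Liouville field theory is known to give conformally covariant correlation functions when the charges satisfy a neutrality condition. We construct the theory on the hyperbolic plane for every coupling $b\in(0,1)$ and all charges with $\Re\alpha_j>-\frac1{2b}$, with no neutrality condition. The correlation functions are limits of a cutoff path integral. They are moments of a single M\"obius covariant random holomorphic function, whose zeros form a Coulomb gas at inverse temperature $4b^2$.

We prove the quantum Liouville equation, global conformal covariance, the Virasoro Ward identities and a BPZ equation. We compute the one-point function and a family of two-point functions in closed form. For non-real total charge we prove a convergent operator product expansion, with discrete spectrum and timelike DOZZ coefficients. The starting point is a Selberg-type evaluation of two-dimensional Coulomb-gas integrals that holds at every $b\in(0,1)$.
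\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Liouville field theory describes a random metric $e^{2b\phi}|dx|^2$ on a surface. In its \emph{spacelike} version the correlation functions have been constructed and computed by probabilistic methods \cite{dkrv,krv}. In the \emph{timelike} version the sign of the kinetic term is reversed. One expects a conformal field theory of central charge $1-6Q^2\le1$, where $Q:=b-\frac1b$, governed by the timelike DOZZ constants of \cite{schomerus,zam,kp}. Harlow, Maltz and Witten \cite{hmw} raised the problem of obtaining such a theory from a path integral.

On the sphere this has been done when $w:=(Q-\sum_j\alpha_j)/b$ is a positive integer, the \emph{charge-neutral} case \cite{giribet,gkr,ch25}. For other charges the zero mode must be integrated along an infinite contour. Usciati, Guillarmou, Rhodes and Santachiara \cite{ugrs} proposed a Hankel contour, and solved a model whose interaction lives on a circle. Chatterjee \cite{ch26} evaluated several non-neutral correlation functions at $b=\frac1{\sqrt2}$, where the Coulomb gas is determinantal, and asked about other couplings. Cercl\'e and Usciati \cite{cu} derived Ward identities, BPZ equations and the first terms of an operator product expansion for $b<\frac1{\sqrt2}$. Their results assume a decay conjecture, and they leave global conformal covariance open. Boundary versions of the theory have been studied in physics, by the bootstrap and by extrapolation from neutral charges \cite{bb,gs,bgpt}. None of these works constructs conformally covariant correlation functions for general charges from the path integral.

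\subsection{Correlation functions without charge neutrality}

We work on the unit disk $\D$, with the formal action
\[
I(\phi):=\frac1{4\pi}\int_\D\bigl(-|\nabla\phi|^2+4\pi\mu e^{2b\phi}\bigr)d^2x,\qquad b\in(0,1),\quad \mu<0,
\]
and the boundary condition $\phi=+\infty$ on $\partial\D$. The classical solution $e^{2b\phi}=(\pi b^2|\mu|)^{-1}(1-|x|^2)^{-2}$ is the complete hyperbolic metric. This is the timelike counterpart of the pseudosphere of Zamolodchikov and Zamolodchikov \cite{zz}.

Write $V_\alpha$ for the renormalized exponential $e^{2\alpha\phi}$. Throughout, $x_1,\dots,x_k\in\D$ are distinct and
\begin{equation}\label{cond}
\Re\alpha_j>-\frac1{2b}\quad\text{for each }j.
\end{equation}
This is the range in which the Coulomb-gas integrals converge. It contains the physical charges $\alpha_j\in\frac Q2+\ii\R$. In \S\ref{expand} we define a cutoff path integral $C(\balpha,\bx,c)$ over fields whose zero mode, the boundary average, equals $c$. With $C(c)$ denoting the case $k=0$, the correlation functions are
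\begin{equation}\label{corr}
\Bigl\langle\prod_{j=1}^kV_{\alpha_j}(x_j)\Bigr\rangle:=\lim_{c\to+\infty}\frac{C(\balpha,\bx,c)}{C(c)}.
\end{equation}

\medskip\noindent\textbf{Main message of this paper.} For every $b\in(0,1)$, the limits \eqref{corr} exist under \eqref{cond} alone and have the structure of a conformal field theory. In particular:
\begin{itemize}
\item they are moments of one random holomorphic function, and they satisfy the quantum Liouville equation (Theorems \ref{main} and \ref{eom});
\item they are M\"obius covariant and satisfy the Virasoro Ward identities (Theorems \ref{global} and \ref{local});
\item the one-point function and a family of two-point functions are explicit (Theorem \ref{exact});
\item they have a convergent operator product expansion with timelike DOZZ coefficients (Theorem \ref{ope}).
\end{itemize}
These results concern negative curvature, and we do not solve the non-neutral problem on the sphere. For $\mu>0$ one obtains the same limits, up to the phase $e^{\ii\pi\sum_j\alpha_j/b}$, by sending $c$ to infinity along the line $\Im c=\frac\pi{2b}$. Also, we use one particular cutoff, and do not prove that other cutoffs give the same limit.

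\subsection{Expanding the path integral and why half-strength images are special}\label{expand}

As in \cite{ch25,ch26}, the wrong-sign Gaussian field is represented by $\ii$ times a real one. For $t\in\{1,\frac12\}$ let $X_t$ be the centered Gaussian field on $\D$ with covariance
\[
G_t(x,y):=-\ln|x-y|+t\ln|1-x\bar y|.
\]
Thus $X_1$ is the Dirichlet free field, and $X_{1/2}$ is $X_1$ plus an independent harmonic field that vanishes at $0$. With circle averages at radius $\epsilon$, the expectation of $\prod_j\epsilon^{-2\alpha_j^2}e^{2\ii\alpha_jX_t(x_j)}$ is
\[
\cF_t(\balpha,\bx):=\prod_{i<j}|x_i-x_j|^{4\alpha_i\alpha_j}\prod_{i,j}(1-x_i\bar x_j)^{-2t\alpha_i\alpha_j}.
\]
Our cutoff is $\phi=c+\ii X_{1/2}$, so the boundary values fluctuate about $c$. Expanding the interaction in powers of $\mu$ leads to the definition
\begin{equation}\label{series}
C(\balpha,\bx,c):=e^{2c\Sigma}\sum_{n=0}^\infty\frac{(-\mu e^{2bc})^n}{n!}\int_{\D^n}\cF_{1/2}\bigl((\balpha,b,\dots,b),(\bx,z)\bigr)\,d^2z_1\cdots d^2z_n,
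\end{equation}
where $\Sigma:=\sum_j\alpha_j$. Put $g:=b^2$. The $n$ screening charges have the weight
\begin{equation}\label{wn}
w_n(z):=\prod_{i<j}|z_i-z_j|^{4g}\;\Pi(z),\qquad\Pi(z):=\prod_{i,j}(1-z_i\bar z_j)^{-g}.
\end{equation}

The reason for taking $t=\frac12$ is that $\Pi$ is then the Cauchy kernel of the Jack polynomials with parameter $1/g$. This makes the Calogero--Sutherland operator symmetric with respect to $w_n$, a property that replaces the determinantal structure of \cite{ch26} and holds for all $b$. The boundary fluctuations disappear as $c\to\infty$: only the Dirichlet kernel $G_1$ appears in the limit.

The integrand \eqref{wn} is that of the $A_2$ Selberg integrals, which were evaluated over real chains by Tarasov and Varchenko \cite{tv} and Warnaar \cite{warnaar}. Jack expansions for Coulomb gases on the circle go back to Fendley, Lesage and Saleur \cite{fls}. At $g=\frac12$, $w_n$ is the eigenvalue density of the truncated circular orthogonal ensemble, found by Killip and Kozhan \cite{kk}. Random holomorphic functions were obtained as limits of truncated unitary ensembles by Krishnapur \cite{krishnapur}.

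\medskip\noindent\textbf{Organization.} The results are in \S\ref{results}, an outline of the argument is in \S\ref{sketch}, and the proofs are in \S\ref{proofs}. The Appendix lists the facts about Jack polynomials that we use and proves two analytic lemmas.

\section{Results}\label{results}

We write $\gamma(x):=\Gamma(x)/\Gamma(1-x)$, $d\nu(z):=\pi^{-1}d^2z$, and
\[
g=b^2,\qquad h:=\frac{1-g}{2g},\qquad K:=-\gamma(-g)>0,\qquad s_j:=2b\alpha_j,\qquad\Delta_\alpha:=\alpha(\alpha-Q).
\]
Condition \eqref{cond} says that $\Re s_j>-1$. A product $\prod_jV_{\alpha_j}(x_j)$ is abbreviated $\bV$.

\subsection{The Coulomb-gas integrals}

A \emph{signature} is a nonincreasing vector $\lambda\in\Z^n$. Put $\ell_i(\lambda):=\lambda_i+g(n-i)$. Let $P_\lambda$ be the Jack Laurent polynomial with parameter $1/g$, and let $\|\cdot\|_n$ be the $L^2$ norm for the probability measure on the unit torus with density proportional to $\prod_{i<j}|z_i-z_j|^{2g}$ (see \S\ref{jack}). Define
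\[
[F,G]_s:=\frac1{n!}\int_{\D^n}F(z)G(\bar z)\prod_i|z_i|^{2s}\,w_n(z)\,d\nu^n(z),\qquad Z_n(s):=[1,1]_s.
\]
The following theorem is proved in \S\ref{selbergpf}.

\begin{thm}\label{selberg}
If $\lambda,\kappa$ are signatures and $\Re s+\min(\lambda_n,\kappa_n)>-1$, then
\begin{equation}\label{orth}
[P_\lambda,P_\kappa]_s=\delta_{\lambda\kappa}\,\frac{\Gamma(1+gn)\Gamma(1-g)^n}{n!\,\Gamma(1+g)^n}\,\|P_\lambda\|_n^2\prod_{i=1}^n\frac{\Gamma(\ell_i(\lambda)+s+1)}{\Gamma(\ell_i(\lambda)+s+2-g)}.
\end{equation}
In particular, for $\Re s>-1$,
\begin{equation}\label{Zn}
Z_n(s)=K^n\,\frac{\Gamma(1+gn)}{n!}\,\frac{\Gamma(s+2-g+gn)}{\Gamma(s+2-g)}\,\frac{\Gamma(\frac{s+1}g)}{\Gamma(\frac{s+1}g+n)}.
\end{equation}
\end{thm}

\subsection{The $k$-point functions}

Let $(z_1,\dots,z_n)$ have density proportional to $w_n$, and let $\vartheta$ be an independent uniform angle. With $B_z(x):=(z-x)/(1-\bar zx)$ and $t_n:=g^{-1/2}(n+1)^h$, define
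\[
f_n:=e^{\ii\vartheta}\,t_n\prod_{i=1}^nB_{z_i}.
\]
The next two theorems are proved in \S\ref{mainpf}.

\begin{thm}\label{main}
For every $b\in(0,1)$, $f_n$ converges in law, uniformly on compact sets, to a random holomorphic function $f$ on $\D$. Under \eqref{cond}, the series \eqref{series} converges absolutely, the limit \eqref{corr} exists, and
\begin{equation}\label{rep}
\langle\bV\rangle=\bigl(\pi\mu\gamma(-b^2)\bigr)^{-\Sigma/b}\,\cF_1(\balpha,\bx)\;\E\prod_{j=1}^k|f(x_j)|^{4b\alpha_j}.
\end{equation}
It is continuous in $\bx$ and holomorphic in $\balpha$.
\end{thm}

So the timelike Liouville field is $\phi=\ii X_1+2b\ln|f|+\text{const}$, with $X_1$ and $f$ independent. It satisfies the Schwinger--Dyson equation of the action $I$. To state this, put $\langle\phi(y)\bV\rangle:=\frac12\partial_\alpha\langle V_\alpha(y)\bV\rangle|_{\alpha=0}$.

\begin{thm}\label{eom}
For every measurable $\Phi\ge0$,
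\begin{equation}\label{gibbs}
\E\sum_{y:\,f(y)=0}\Phi(y,f/B_y)=\frac1K\int_\D\E\bigl[\Phi(y,f)|f(y)|^{4g}\bigr]\frac{d\nu(y)}{(1-|y|^2)^{2g}}.
\end{equation}
Consequently, as distributions in $y$,
\[
\frac1{2\pi}\nabla_y^2\langle\phi(y)\bV\rangle+2b\mu\langle V_b(y)\bV\rangle=2\sum_j\alpha_j\delta_{x_j}(y)\langle\bV\rangle.
\]
\end{thm}

Equation \eqref{gibbs} is a Georgii--Nguyen--Zessin equation. It says that the zeros of $f$ form a Coulomb gas with pair potential $G_1$ at inverse temperature $4b^2$.

\subsection{Conformal symmetry}

The two theorems of this subsection are proved in \S\ref{confpf}.

\begin{thm}\label{global}
For every conformal automorphism $\psi$ of $\D$, the function $(\psi')^h\,f\circ\psi$ has the same law as $f$. Consequently
\[
\Bigl\langle\prod_jV_{\alpha_j}(x_j)\Bigr\rangle=\prod_j|\psi'(x_j)|^{2\Delta_{\alpha_j}}\Bigl\langle\prod_jV_{\alpha_j}(\psi(x_j))\Bigr\rangle.
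\]
\end{thm}

For the local symmetry, suppose that all $x_j\ne0$, and define $q_l$ and $u_l$ by
\[
\log\frac{f(y)}{f(0)}=-\sum_{l\ge1}\frac{q_ly^l}l\quad(y\text{ near }0),\qquad u_l:=\frac1b\sum_j\alpha_j(x_j^{-l}-\bar x_j^{\,l}).
\]
Put $\hat q_l:=q_l+u_l$. By \eqref{rep}, inserting $\partial\phi(y)$ in $\langle V_\alpha(0)\bV\rangle$ amounts to inserting a function with expansion $\alpha/y-b\sum_l\hat q_ly^{l-1}$ in the expectation. The stress tensor, of central charge $1-6Q^2$, is $(\partial\phi)^2+Q\partial^2\phi$. Its coefficient of $y^{m-2}$ is
\begin{equation}\label{desc}
b^2\sum_{0<l<m}\hat q_l\hat q_{m-l}-b\bigl(2\alpha+(m-1)Q\bigr)\hat q_m.
\end{equation}
We define $\langle L_{-m}V_\alpha(0)\bV\rangle$ by inserting \eqref{desc} in the expectation that gives $\langle V_\alpha(0)\bV\rangle$.

\begin{thm}\label{local}
Let $m\ge1$ and $4b\Re\alpha>m-2$. Then, as distributions in $\bx$,
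\[
\langle L_{-m}V_\alpha(0)\bV\rangle=\mathcal D_m\langle V_\alpha(0)\bV\rangle,
\]
where
\[
\mathcal D_m:=\sum_j\Bigl(-x_j^{1-m}\partial_{x_j}+(m-1)\Delta_{\alpha_j}x_j^{-m}+\bar x_j^{\,m+1}\partial_{\bar x_j}+(m+1)\Delta_{\alpha_j}\bar x_j^{\,m}\Bigr).
\]
In particular we have the BPZ equation $b^2\partial_y^2\langle V_{1/2b}(y)\bV\rangle|_{y=0}=\mathcal D_2\langle V_{1/2b}(0)\bV\rangle$.
\end{thm}

The terms in $\bar x_j$ are those of the image points, as required by a conformal boundary condition.

\subsection{The one- and two-point functions}

The following formulas are proved in \S\ref{exactpf}.

\begin{thm}\label{exact}
For $\Re\alpha>-\frac1{2b}$ we have $\langle V_\alpha(x)\rangle=U(\alpha)(1-|x|^2)^{-2\Delta_\alpha}$, where
\[
U(\alpha)=\bigl(\pi\mu\gamma(-b^2)\bigr)^{-\alpha/b}\,\frac{\Gamma(2-b^2)\,\Gamma(b^{-2}+2\alpha/b)}{\Gamma(b^{-2})\,\Gamma(2-b^2+2b\alpha)}.
\]
Moreover
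\[
\langle V_\alpha(0)V_{1/2b}(x)\rangle=U\bigl(\alpha+\tfrac1{2b}\bigr)\,|x|^{2\alpha/b}(1-|x|^2)^{1/(2b^2)}\,{}_2F_1\Bigl(\frac1{b^2},\,\frac{2\alpha}b+\frac2{b^2}-1;\,\frac{2\alpha}b+\frac1{b^2};\,|x|^2\Bigr).
\]
\end{thm}

Substituting $(b,\alpha)\to(\ii b,\ii\alpha)$ in the spacelike formula of \cite{zz} gives $U(\alpha)$ multiplied by $\sin(\pi b^{-2}+2\pi\alpha/b)/\sin(\pi b^{-2})$. As with the DOZZ formula, the timelike answer is therefore not the analytic continuation of the spacelike one.

By \eqref{gibbs} and Theorems \ref{global} and \ref{exact}, for each $\beta=4b^2\in(0,4)$ the zeros of $f$ form a M\"obius invariant Coulomb gas, with intensity $(\frac4\beta-1)(1-|x|^2)^{-2}d\nu(x)$. For $\beta=2$, the independent Verblunsky coefficients of \cite{kk}, read backwards as Schur parameters of $\prod_iB_{z_i}$, identify $f$ as twice the Gaussian power series of Peres and Vir\'ag \cite{pv}. We do not use this identification.

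\subsection{The operator product expansion}

For an integer $w\ge0$, put
\[
C_w(\alpha_1,\alpha_2):=(-\pi\mu)^w\prod_{j=0}^{w-1}\frac{\gamma((j+1)g)\,\gamma(1+s_1+jg)\,\gamma(1+s_2+jg)}{\gamma(g)\,\gamma(2+s_1+s_2+(w-1+j)g)}.
\]
This is the timelike DOZZ constant at $(\alpha_1,\alpha_2,Q-\alpha_1-\alpha_2-wb)$, normalized so that $C_0=1$ \cite{giribet,ch25}. The last theorem is proved in \S\ref{opepf}.

\begin{thm}\label{ope}
Assume \eqref{cond}, and let $\bV=\prod_{j\ge3}V_{\alpha_j}(x_j)$ with all $x_j\ne0$. The function $\alpha\mapsto\langle V_\alpha(0)\bV\rangle$ extends holomorphically to all non-real $\alpha$. If $\alpha:=\alpha_1+\alpha_2\notin\R$, then for all small $x\ne0$,
\[
\langle V_{\alpha_1}(0)V_{\alpha_2}(x)\bV\rangle=\sum_{w=0}^\infty|x|^{2(\Delta_{\alpha+wb}-\Delta_{\alpha_1}-\Delta_{\alpha_2})}\,\mathcal G_w(x,\bar x).
\]
The series converges absolutely, the $\mathcal G_w$ are holomorphic in a common neighborhood of $(0,0)$, and
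\[
\mathcal G_w(0,0)=C_w(\alpha_1,\alpha_2)\,\langle V_{\alpha+wb}(0)\bV\rangle.
\]
\end{thm}

The channels $w=0,1$ are those found conditionally on the sphere in \cite{cu}, where discrete contributions to the spectrum were predicted. Here the expansion is entirely discrete.

\section{Proof sketch and main ideas}\label{sketchsec}

The measure $w_n\,d\nu^n$ satisfies two kinds of integration by parts identity. The first comes from holomorphic vector fields tangent to the circle, and would hold for any image strength. The second involves the Calogero--Sutherland operator, and is special to $t=\frac12$. Together they give a one-box recursion for $[P_\lambda,P_\kappa]_s$, and hence Theorem \ref{selberg}. That theorem shows that $f_n$ is tight, and it identifies the \emph{tilted moments} $\E[|f(0)|^{2s}\Psi(q,\bar q)]$ of every limit point, for polynomials $\Psi$ and large $\Re s$.

This is not yet enough, because $\E|f(0)|^{2m}$ grows like $(m!)^{1/g-1}$, too fast for the method of moments when $b$ is small. We also use \eqref{gibbs}, which expresses any expectation as a series of integrals over the zeros in a small disk $|z|<R$. When $\Im s>0$, we rotate the integration in $\ln|z|$ onto a vertical ray. The complexified zeros then stay on the circle $|z|=R$, and each costs a factor of order $1/\Im s$. For large $\Im s$ the series is a small perturbation of its first term, and a contraction argument shows that there is only one limit point. The same rotation gives the negative moments and the operator product expansion.

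Finally, the identities of the first kind contain a boundary term of order $n$ that breaks conformal symmetry. A suitable combination with the Calogero--Sutherland identity cancels it, and the Virasoro Ward identities remain.

\section{Proofs}\label{proofs}

Constants may depend on $b$ and may change from line to line. They never depend on $n$. We write $M_r(f):=\max_{|x|\le r}|f(x)|$. The labels (J1)--(J5) refer to \S\ref{jack}.

\subsection{Coulomb-gas integrals}

\subsubsection{Two identities}

Put $D_i:=z_i\partial_{z_i}$ and $\bar D_i:=\bar z_i\partial_{\bar z_i}$. For $k\in\Z$ define
\[
p_k:=\sum_iz_i^k,\qquad\bar p_k:=\sum_i\bar z_i^k,\qquad J_k:=p_k-\bar p_{-k},\qquad v_k:=\sum_i(z_i^kD_i-\bar z_i^{-k}\bar D_i).
\]
For $k>0$ let $\eta_k:=p_k$ and $\eta_{-k}:=\bar p_k$. Let $\epsilon_k$ be the sign of $k$, and let $(a*a')_k:=\sum_la_la'_{k-l}$, summed over $l$ strictly between $0$ and $k$. Put $\cV_k:=v_k+S_k$, where $S_0:=0$ and otherwise
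\begin{equation}\label{Sk}
S_k:=\epsilon_kg\bigl[n\eta_k+(\eta*\eta-\epsilon_k\,\eta*J+J*J)_k\bigr]+(1-g)\bigl[k(2\eta_k-\epsilon_kJ_k)+J_k\bigr].
\end{equation}
The Calogero--Sutherland operator is
\begin{equation}\label{CS}
H:=\sum_iD_i^2+g\sum_{i<j}\frac{z_i+z_j}{z_i-z_j}(D_i-D_j),
\end{equation}
and $\bar H$ is the same operator in the variables $\bar z_i$.

\begin{lmm}\label{ident}
If $\Phi\in C^2(\overline\D^n)$ vanishes near $\{z_1\cdots z_n=0\}$, then
\[
\int(\cV_k\Phi)\,w_n\,d\nu^n=0\quad(k\in\Z),\qquad\int(H\Phi-\bar H\Phi)\,w_n\,d\nu^n=0.
\]
\end{lmm}

\begin{proof}
The function $v_k|z_i|^2=|z_i|^2\bar z_i^{-k}(|z_i|^{2k}-1)$ vanishes on the unit circle. By Lemma \ref{ibp}, the first identity follows once we check that $S_k=\operatorname{div}v_k+v_k\ln w_n$. For $k>0$, summing geometric progressions gives
\begin{gather*}
\operatorname{div}v_k=(k+1)p_k+(k-1)\bar p_{-k},\qquad v_k\ln\Pi=-g\sum_{l=1}^kp_l\bar p_{l-k},\\
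v_k\ln\prod_{i<j}|z_i-z_j|^{4g}=g\bigl[(2n-k-1)p_k+(p*p)_k+(\bar p*\bar p)_{-k}-(k-1)\bar p_{-k}\bigr].
\end{gather*}
Since $\bar p_{-l}=\eta_l-J_l$ for $l>0$, these add up to \eqref{Sk}. The case $k<0$ follows by conjugation, and $v_0$ generates rotations.

For the second identity, let $\Omega:=\prod_{i<j}|z_i-z_j|^{4g}\prod_i|z_i|^2$ and $W:=\Omega\Pi$, and put
\[
\mathcal L:=\Omega^{-1}\sum_i(D_i\Omega D_i-\bar D_i\Omega\bar D_i)=H-\bar H+(g(n-1)+1)v_0.
\]
By (J2) and (J5), $\mathcal L\Pi=0$. Let $N_i:=D_i+\bar D_i$ and $\Theta_i:=D_i-\bar D_i$ be the radial and angular derivatives. Then
\begin{align*}
2W\mathcal L\Phi&=2\Omega(\Pi\mathcal L\Phi-\Phi\mathcal L\Pi)\\
&=\sum_i\Theta_i\bigl[\Omega(\Pi N_i\Phi-\Phi N_i\Pi)\bigr]+\sum_iN_i\bigl[\Omega(\Pi\Theta_i\Phi-\Phi\Theta_i\Pi)\bigr]\\
&=\sum_i\Theta_i\bigl[W(2N_i\Phi+\Phi N_i\ln\Omega)\bigr]-\sum_iN_i\bigl[W\Phi\,\Theta_i\ln(\Omega\Pi^2)\bigr].
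\end{align*}
The last step uses $\Omega(\Pi\Theta_i\Phi-\Phi\Theta_i\Pi)=\Theta_i(W\Phi)-W\Phi\,\Theta_i\ln(\Omega\Pi^2)$ and $N_i\Theta_i=\Theta_iN_i$. Dividing by $\prod_i|z_i|^2$, we get $2w_n\mathcal L\Phi=\operatorname{div}(w_nY)$ with
\[
Y:=\sum_i(2N_i\Phi+\Phi N_i\ln\Omega)\,\Theta_i-\Phi\sum_i\bigl(\Theta_i\ln(\Omega\Pi^2)\bigr)N_i.
\]
Now $\Omega\Pi^2$ is $\prod_{i<j}|B_{z_i}(z_j)|^{4g}$ times a function of the moduli $|z_i|$. The identity $|1-z\bar y|^2=|z-y|^2+(1-|z|^2)(1-|y|^2)$ gives
\[
|\Theta_i\ln(\Omega\Pi^2)|\le C\sum_{j\ne i}\frac{(1-|z_i|^2)(1-|z_j|^2)}{|z_i-z_j|\,|1-z_i\bar z_j|^2}\le C\sum_{j\ne i}\min\Bigl(\frac1{|z_i-z_j|},\frac{1-|z_i|}{|z_i-z_j|^2}\Bigr).
\]
So Lemma \ref{ibp} applies to $Y$, and $\int(\mathcal L\Phi)w_n\,d\nu^n=0$. The $v_0$ term integrates to zero by the first identity.
\end{proof}

\subsubsection{Proof of Theorem \ref{selberg}}\label{selbergpf}

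Multiplying both polynomials by $z_1\cdots z_n$ shifts $s$ by one. By this and analyticity, we may assume that $\lambda,\kappa$ are partitions and that $s\ge3$ is real. By a cutoff near $z_i=0$, Lemma \ref{ident} with $|k|\le1$ then applies to $F(z)G(\bar z)\prod_i|z_i|^{2s}$, for Laurent polynomials $F,G$ with exponents at least $-1$.

Let $\mathcal E(\lambda):=\sum_i\ell_i(\lambda)^2$. The identities for $\cV_0$ and $H-\bar H$, with (J2), show that two Jack polynomials with exponents at least $-1$ are orthogonal unless they have the same degree and the same $\mathcal E$. The identity for $\cV_{-1}$ reads
\begin{equation}\label{mob}
\Bigl[\Bigl(\sum_iz_i^{-1}D_i+sp_{-1}\Bigr)F,\,G\Bigr]_s=\Bigl[F,\,\Bigl(\sum_iz_iD_i+(s+gn+2-2g)p_1\Bigr)G\Bigr]_s.
\end{equation}
With $H':=H+g(n-1)\sum_iD_i$, we have
\[
H'p_1-p_1H'=2\sum_iz_iD_i+(1+2g(n-1))p_1,\qquad H'p_{-1}-p_{-1}H'=-2\sum_iz_i^{-1}D_i+p_{-1}.
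\]
Combine this with (J2) and (J3). The operator on the right of \eqref{mob} maps $P_\tau$ to
\[
\sum_i(\ell_i(\tau)+s+2-g)\,\psi_i(\tau)\,P_{\tau+e_i}.
\]
The operator on the left maps $P_\lambda$ to a combination of the $P_\tau$ with $\tau=\lambda-e_i$. Since $p_{-1}$ is adjoint to $p_1$ on the torus, the coefficients are
\[
(\ell_i(\tau)+s+1)\,\psi_i(\tau)\,\|P_\lambda\|_n^2/\|P_\tau\|_n^2.
\]

We prove orthogonality by induction on the degree. Let $\lambda,\kappa$ be partitions with the same positive degree and the same $\mathcal E$. Write $\kappa=\tau+e_j$ with $\tau$ a partition, put $\ell:=\ell_j(\tau)\ge0$, and take $F=P_\lambda$, $G=P_\tau$ in \eqref{mob}. Adding $e_i$ raises $\mathcal E$ by $2\ell_i+1$, and the $\ell_i$ of a signature are distinct. Hence only $P_\kappa$ contributes on the right. On the left, only a term with $\ell_i(\lambda-e_i)=\ell$ can contribute. As $\ell\ge0$, such a $\lambda-e_i$ is a partition. By induction it contributes only if $\lambda-e_i=\tau$, which forces $i=j$ and $\lambda=\kappa$. So $[P_\lambda,P_\kappa]_s=0$ for $\lambda\ne\kappa$, and
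\[
\frac{[P_\kappa,P_\kappa]_s}{\|P_\kappa\|_n^2}=\frac{\ell+s+1}{\ell+s+2-g}\cdot\frac{[P_\tau,P_\tau]_s}{\|P_\tau\|_n^2}.
\]

This proves \eqref{orth} up to a factor depending only on $s$ and $n$. Taking $\lambda=(1,\dots,1)$ shows that the factor has period one in $s$. Substituting $|z_i|^2=1-y_i/s$ and using dominated convergence and (J4), we get
\[
\lim_{s\to\infty}s^{n(1-g)}Z_n(s)=\frac{\Gamma(1-g)^n}{n!}\,\frac{\Gamma(1+gn)}{\Gamma(1+g)^n}.
\]
So the factor tends to one, and hence equals one. For $\lambda=0$ the product in \eqref{orth} telescopes to \eqref{Zn}. \qed

\subsection{Moment estimates}

\subsubsection{Positive moments}

Put $A_n(x):=\prod_i(1-\bar z_ix)$. Near $x=0$,
\begin{equation}\label{logs}
\log\frac{f_n(x)}{f_n(0)}=-\sum_{k\ge1}\frac{J_{-k}x^k}k,\qquad\log A_n(x)=-\sum_{k\ge1}\frac{\eta_{-k}x^k}k.
\end{equation}
Thus $q_k=J_{-k}$ and $\bar q_k=-J_k$. Also $f_n(x)A_n(x)=f_n(0)\prod_i(1-x/z_i)$. By \eqref{Zn} and Stirling's formula,
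\begin{equation}\label{Un}
U_n(s):=\E|f_n(0)|^{2s}=t_n^{2s}\frac{Z_n(s)}{Z_n(0)}\longrightarrow U_\infty(s):=\frac{\Gamma(2-g)\Gamma(\frac{s+1}g)}{\Gamma(\frac1g)\Gamma(s+2-g)}.
\end{equation}
For a box $\square=(i,j)$ of a partition let $\ct(\square):=j-1-g(i-1)$. By \eqref{orth} and (J1), for partitions with at most $n$ parts and $\Re s>\max(\lambda_1,\kappa_1)-1$,
\begin{equation}\label{tilted}
\E\bigl[|f_n(0)|^{2s}P_\lambda(1/z)P_\kappa(1/\bar z)\bigr]=\delta_{\lambda\kappa}\,U_n(s)\,\|P_\lambda\|_n^2\prod_{\square\in\lambda}\Bigl(1+\frac{1-g}{s-\ct(\square)}\Bigr).
\end{equation}

\begin{lmm}\label{pos}
For each $r<1$ there is $C_r$ such that, for all $n$ and all $m\ge1$,
\[
\E\bigl[M_r(f_n)^m+M_r(A_n)^m+M_r(1/A_n)^m\bigr]\le e^{C_rm^2}.
\]
\end{lmm}

\begin{proof}
By subharmonicity it suffices to bound even moments at a point $x$, locally uniformly in $x$. By \eqref{orth} with $s=0$ and (J4), $\E|F(z)|^2\le\|F\|_\infty^2$ for symmetric functions $F$. Hence $\E|A_n(x)|^{\pm2m}\le(1-|x|^2)^{-m^2/g}$.

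Let $m$ be an integer. By (J1), $\prod_i(1-x/z_i)^m$ involves only the $P_\lambda(1/z)$ with $\lambda_1\le m$. For their boxes $m-\ct(\square)\ge1$. For each $\epsilon>0$, the number of boxes with $m-\ct(\square)\le1/\epsilon$ is bounded independently of $m$ and $\lambda$. So the product in \eqref{tilted} at $s=m$ is at most $C_\epsilon(1+\epsilon)^{|\lambda|}$, and for $(1+\epsilon)|x|^2<1$,
\[
\E|f_n(x)A_n(x)|^{2m}\le C_\epsilon\,U_n(m)\bigl(1-(1+\epsilon)|x|^2\bigr)^{-m^2/g}.
\]
Finally,
\[
\frac{U_n(l+1)}{U_n(l)}=t_n^2\prod_{k=0}^{n-1}\Bigl(1-\frac{1-g}{gk+l+2-g}\Bigr)\le t_n^2\Bigl(1+\frac{gn}{l+2}\Bigr)^{-2h}\le C(l+2)^{2h},
\]
so $U_n(m)\le e^{Cm^2}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsubsection{Summing over the zeros in a small disk}

For $y=(y_1,\dots,y_k)$ write $B_y:=\prod_iB_{y_i}$. Splitting $w_n$ into $k$ and $n-k$ variables gives
\begin{equation}\label{palm}
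\E\sum_y\Phi(y,f_n/B_y)=d_{n,k}\int w_k(y)\,\E\Bigl[\Phi\Bigl(y,\frac{t_nf_{n-k}}{t_{n-k}}\Bigr)\prod_i|f_{n-k}(y_i)|^{4g}|A_{n-k}(y_i)|^{2g}\Bigr]d\nu^k(y).
\end{equation}
The sum is over ordered $k$-tuples of distinct zeros, and $d_{n,k}:=t_{n-k}^{-4gk}Z_{n-k}(0)/Z_n(0)$. By \eqref{Zn}, $d_{n,1}\to1/K$. Since $t_{n+1}/t_n\le2^h$, it follows that $d_{n,k}\le e^{Ck^2}$.

Let $0<R\le\frac14$, and let $\cH$ be the set of functions with no zero in $|x|\le R$. We will often insert into an expectation the identity
\begin{equation}\label{unity}
1=\sum_{k\ge0}\frac1{k!}\sum_{y:\ |y_i|\le R}1_\cH(f/B_y).
\end{equation}

To deform the resulting integrals, take angles $\theta_j$ and complex numbers $\sigma_j$ with $\Re\sigma_1\le\dots\le\Re\sigma_k$. Put $z_j:=e^{\sigma_j+\ii\theta_j}$, $\tilde z_j:=e^{\sigma_j-\ii\theta_j}$, and
\[
\omega_{k,s}:=\prod_{i<j}e^{4g\sigma_j}\Bigl(1-\frac{z_i}{z_j}\Bigr)^{2g}\Bigl(1-\frac{\tilde z_i}{\tilde z_j}\Bigr)^{2g}\prod_je^{(2s+2)\sigma_j}\frac{d\sigma_j\,d\theta_j}\pi.
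\]
If $\Re\sigma$ is nondecreasing along a path, integration of $\Psi(z,\tilde z)\,\omega_{k,s}$ over that path means integration over all angles and over $\sigma_1,\dots,\sigma_k$ placed in this order along it. For symmetric $\Psi$,
\[
\int_{(-\infty,\ln R]}\Psi\,\omega_{k,s}=\frac1{k!}\int_{(R\D)^k}\Psi(z,\bar z)\prod_{i<j}|z_i-z_j|^{4g}\prod_j|z_j|^{2s}\,d\nu^k.
\]
Separating the first $w$ variables from the last $l$ gives
\begin{equation}\label{factor}
\omega_{w+l,s}=\omega_{w,s}\;\omega_{l,s+2gw}\prod_{i\le w<j}\Bigl(1-\frac{z_i}{z_j}\Bigr)^{2g}\Bigl(1-\frac{\tilde z_i}{\tilde z_j}\Bigr)^{2g}.
\end{equation}
Let $\Gamma_R$ be the vertical ray from $\ln R+\ii\infty$ down to $\ln R$. On it $|z_j|=|\tilde z_j|=R$, and for $\Im s>0$,
\begin{equation}\label{mass}
\int_{\Gamma_R}|\omega_{k,s}|\le\frac{(2R)^{2gk(k-1)}}{k!}\Bigl(\frac{R^{2\Re s+2}}{\Im s}\Bigr)^k.
\end{equation}
The next lemma holds for any $R>0$. It is proved in \S\ref{rotpf}.

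\begin{lmm}\label{rot}
Let $\Im s>0$.
\begin{enumerate}
\item[(a)] Let $\Psi$ be continuous on $\{r\le|z_j|,|\tilde z_j|\le R\}$ and holomorphic inside. In $\int\Psi\,\omega_{k,s}$, the path $[\ln r,\ln R]$ may be replaced by $\Gamma_r$ reversed, followed by $\Gamma_R$.
\item[(b)] Suppose that $\Psi$ is as in (a) for every $r>0$, and that $|\Psi|\le C\prod_j|z_j|^{-L}$ whenever $|z_j|=|\tilde z_j|$ for all $j$, where $L<2\Re s+2$. Then the path $(-\infty,\ln R]$ may be replaced by $\Gamma_R$.
\end{enumerate}
\end{lmm}

\subsubsection{Negative moments}

\begin{lmm}\label{neg}
\begin{enumerate}
\item[(a)] For all sufficiently small $R$ and all $t\in\R$, $\sup_n\E[1_\cH(f_n)|f_n(0)|^{2t}]<\infty$.
\item[(b)] For real $s_j>-1$, $\sup_n\E\prod_j|f_n(x_j)|^{2s_j}<\infty$, locally uniformly in the distinct points $x_j$.
\end{enumerate}
\end{lmm}

\begin{proof}
(a) Define
\[
m_k(t):=\sup_n\E\bigl[1_\cH(f_n)|f_n(0)|^{2t}M_R(f_n)^{4gk}M_R(A_n)^{2gk}\bigr].
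\]
Suppose that $m_0(t)<\infty$ for all $t>t_0$. This holds with $t_0=0$, and we show that it then holds with $t_0-g/2$.

For $f\in\cH$, Harnack's inequality gives $M_{R/2}\le|f(0)|^{1/3}M_R^{2/3}$, and the three circles theorem gives $M_R^2\le M_{R/2}M_{2R}$. Hence
\[
M_R(f)^{4gk}\le|f(0)|^{gk}M_{1/2}(f)^{3gk}.
\]
By H\"older's inequality and Lemma \ref{pos}, $m_k(t)<\infty$ for $k\ge1$ and $t>t_0-g/2$. For $k\ge2|t|/g$ the total power of $|f(0)|$ lies in $[0,2gk]$, so $m_k(t)\le e^{Ck^2}$ with $C$ independent of $t$ and $R$. Thus for every small enough $R$, with a threshold independent of $t_0$,
\begin{equation}\label{small}
d_{n,k}(1-R^2)^{-gk^2}(2R)^{2gk(k-1)}m_k(t)\le C_te^{-k^2}\qquad(k\ge1),
\end{equation}
where $C_t$ is locally bounded for $t>t_0-g/2$.

The function $W_n(s):=\E[1_\cH(f_n)|f_n(0)|^{2s}]$ is entire, since $t_nR^n\le|f_n(0)|\le t_n$ on this event. Insert \eqref{unity} in $U_n(s)$, apply \eqref{palm}, and use Lemma \ref{rot}(b). With $\Xi:=f_{n-k}^{2g}A_{n-k}^g$ (any branch) and $\Xi^*(x):=\overline{\Xi(\bar x)}$, this gives
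\begin{multline*}
U_n(s)=W_n(s)+\sum_{k=1}^nd_{n,k}\Bigl(\frac{t_n}{t_{n-k}}\Bigr)^{2s}\int_{\Gamma_R}\prod_{i,j}(1-z_i\tilde z_j)^{-g}\\
\times\E\Bigl[1_\cH(f_{n-k})|f_{n-k}(0)|^{2s}\prod_j\Xi(z_j)\Xi^*(\tilde z_j)\Bigr]\omega_{k,s}.
\end{multline*}
This holds for $\Re s>-1$, $\Im s>0$, and so by analytic continuation in the whole upper half-plane. By \eqref{Zn} and Stirling's formula, $|U_n(s)|\le C|\Im s|^{-2}$ on bounded sets. So \eqref{mass}, \eqref{small} and conjugation give, on compact subsets of $\{\Re s>t_0-g/2\}$,
\[
|W_n(s)|\le\frac C{|\Im s|^2}+C\sum_{k\ge1}e^{-k^2}\Bigl(\frac C{|\Im s|}\Bigr)^k\le\exp\bigl(C+C\ln^2|\Im s|\bigr).
\]
The function $\ln^2|\Im s|$ is locally integrable and $\ln|W_n|$ is subharmonic. Hence $W_n(t)$ is bounded in $n$ for each $t>t_0-g/2$.

(b) If $f=B_y\tilde f$ with $y\in(R\D)^k$ and $\tilde f\in\cH$, Jensen's formula gives $M_R(f)\ge R^k|\tilde f(0)|$. By \eqref{unity}, \eqref{palm}, \eqref{small} and part (a), every negative moment of $M_R(f_n)$ is therefore bounded in $n$.

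Fix $r<1$ larger than $R$ and all $|x_j|$. Let $O_1,\dots,O_k$ be disjoint disks of radius $\epsilon$ centered at the $x_j$, with closures in $r\D$. Let $\ln L_j$ be the mean of $\ln|f_n|$ on $\partial O_j$. The function $\ln(M_r(f_n)/|f_n|)$ is nonnegative and superharmonic in $r\D$. By the Riesz representation, its mean on $\partial O_j$ is at most a constant times its infimum on $R\D$. That is, $0\le\ln(M_r/L_j)\le C\ln(M_r/M_R)$. So all positive and negative moments of $L_j$ are bounded in $n$.

By Jensen's formula, $|f_n(x_j)|=L_j\prod_{z_i\in O_j}(|z_i-x_j|/\epsilon)$. Choose $p>1$ with $ps_j>-1$ for all $j$, and let $\chi(z):=\sum_j1_{O_j}(z)(|z-x_j|/\epsilon)^{2ps_j}$, an integrable function. By H\"older's inequality it remains to bound $\E\prod_i(1+\chi(z_i))$. Expand the product. Among $l$ points of $\bigcup_jO_j$, at least $(l^2/k-l)/2$ pairs share a disk. By \eqref{palm} and Lemma \ref{pos}, the expectation is at most
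\[
\sum_{l\ge0}\frac1{l!}\,e^{C_rl^2}\,\epsilon^{2g(l^2/k-l)}\,\|\chi\|_{L^1(\nu)}^l,
\]
which is finite if $\epsilon$ is small.
\end{proof}

\subsection{The $k$-point functions}

\subsubsection{Limit points}

By Lemma \ref{pos} and Montel's theorem, $(f_n,A_n)$ is tight. By Fatou's lemma, every limit point $(f,A)$ satisfies the bounds of Lemmas \ref{pos} and \ref{neg}. In particular $f(0)\ne0$ almost surely. Define $J_k$ and $\eta_k$ for $(f,A)$ by \eqref{logs} and conjugation, and put $\rho:=\ln|f(0)|^2$. The phase of $f(0)$ is uniform and independent of these variables. Cauchy's estimates give
\begin{equation}\label{cauchy}
|J_k|\le C_k\bigl(M_{1/2}(f)/|f(0)|\bigr)^{|k|},\qquad|\eta_k|\le C_kM_{1/2}(A)^{|k|}.
\end{equation}
The same bounds hold for $(f_n,A_n)$. So polynomials in $J,\eta$ are uniformly integrable on any event where $\rho$ is bounded. Let $\mathcal P$ be the set of subsequential limit laws of $f_n$.

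\begin{lmm}\label{limits}
\begin{enumerate}
\item[(a)] At every limit point, $\eta_1,\eta_2,\dots$ are independent centered circular complex Gaussians with $\E|\eta_m|^2=m/g$, and they are independent of $f$. In particular,
\begin{equation}\label{gauss}
\E\prod_j|A(x_j)|^{s_j}=\prod_{i,j}(1-x_i\bar x_j)^{-s_is_j/(4g)}.
\end{equation}
\item[(b)] For each $P\in\mathcal P$ there is $P^{(1)}\in\mathcal P$ such that \eqref{gibbs} holds with $P$ on the left and $P^{(1)}$ on the right.
\item[(c)] For each polynomial $\Psi$ and all large $\Re s$, $\E_P[|f(0)|^{2s}\Psi(q,\bar q)]$ is the same for all $P\in\mathcal P$.
\end{enumerate}
\end{lmm}

\begin{proof}
(a) Let $\Phi$ be a smooth compactly supported function of $\rho,q_1,\dots,q_L,\eta_1,\dots,\eta_L$, and let $1\le m\le L$. Since $|z_i|\ge|f_n(0)|/t_n$, Lemma \ref{ident} applies. We have
\[
v_m\rho=J_m,\qquad v_mJ_k=kJ_{k+m},\qquad v_mp_k=kp_{k+m},\qquad v_m\bar p_k=-k\bar p_{k-m}.
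\]
Here $J_0=0$ and $\bar p_0=n$. Hence $\cV_m\Phi$ equals $n(g\eta_m\Phi-m\,\partial\Phi/\partial\bar\eta_m)$ plus terms that are bounded in $L^1$. In the limit, $\E[g\eta_m\Phi]=m\,\E[\partial\Phi/\partial\bar\eta_m]$. Together with its conjugate, this says that the joint law, multiplied by $\exp(\sum_{m\le L}g|\eta_m|^2/m)$, has zero distributional derivative in every $\eta$ direction. This proves (a).

(b) Pass to a subsequence along which both $(f_n,A_n)$ and $(f_{n-1},A_{n-1})$ converge. Take $k=1$ in \eqref{palm}, with $\Phi$ bounded, continuous and supported in $|y|\le r$. The sum on the left is continuous in $f$ by Hurwitz's theorem. By Jensen's formula it is at most $C\ln(M_{r'}(f)/|f(0)|)$ for $r<r'<1$, so it is uniformly integrable. On the right, use $d_{n,1}\to1/K$, independence, and $\E|A(y)|^{2g}=(1-|y|^2)^{-g}$.

(c) We have $p_{-k}=q_k+\eta_{-k}$. So \eqref{tilted}, \eqref{Un} and (J4) determine the limit of $\E[|f(0)|^{2s}\Psi]$ for every polynomial $\Psi$ in these variables and their conjugates. For large $\Re s$, uniform integrability follows from \eqref{cauchy}. Averaging over the independent $\eta$ changes a polynomial only by terms of lower degree, so it is a bijection on polynomials.
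\end{proof}

\subsubsection{Uniqueness of the limit}

\begin{lmm}\label{unique}
The set $\mathcal P$ has exactly one element.
\end{lmm}

\begin{proof}
Put $P^{(0)}:=P$ and $P^{(l+1)}:=(P^{(l)})^{(1)}$. Iterating Lemma \ref{limits}(b) and using \eqref{unity}, we get for integrable $\Phi$
\begin{multline}\label{hole}
\E_P\Phi(f)=\sum_{l\ge0}\frac{K^{-l}}{l!}\int_{(R\D)^l}\prod_{i<j}|z_i-z_j|^{4g}\prod_{i,j}(1-z_i\bar z_j)^{-2g}\\
\times\E_{P^{(l)}}\Bigl[1_\cH(f)\,\Phi(B_zf)\prod_j|f(z_j)|^{4g}\Bigr]d\nu^l(z).
\end{multline}
Near $0$ define $F:=(f/f(0))^{2g}$ and $F^*(x):=\overline{F(\bar x)}$. If $f\in\cH$, these extend to $|x|\le R$. For $\Re s>0$ and $|y_i|,|\tilde y_i|\le R$, put
\[
\mathcal W_k^P(y,\tilde y):=\E_P\Bigl[1_\cH(f)\,|f(0)|^{2s+4gk}\prod_{i=1}^kF(y_i)F^*(\tilde y_i)\Bigr].
\]
This is continuous, holomorphic in the interior, and bounded by $\E_PM_{1/2}(f)^{2\Re s+4gk}$. Let $a:=(2R/(1-R^2))^{4g}$. By Lemma \ref{pos}, for every small enough $R$,
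\begin{equation}\label{apriori}
\sup_{k,\,P,\,y,\,\tilde y}a^{k(k-1)/2}\,|\mathcal W_k^P(y,\tilde y)|<\infty,\quad\text{locally uniformly in }s.
\end{equation}
For $\Re s>0$ and $\Im s>0$, define
\begin{multline*}
\mathcal T_k^P(y,\tilde y):=\sum_{l\ge0}K^{-l}\int_{\Gamma_R}\mathcal W_{k+l}^{P^{(l)}}\bigl((y,z),(\tilde y,\tilde z)\bigr)\prod_{j,j'}(1-z_j\tilde z_{j'})^{-2g}\\
\times\prod_{i,j}\frac{(1-y_i/z_j)^{2g}(1-\tilde y_i/\tilde z_j)^{2g}}{(1-y_i\tilde z_j)^{2g}(1-\tilde y_iz_j)^{2g}}\;\omega_{l,s+2gk}.
\end{multline*}
The term $l=0$ is $\mathcal W_k^P$. By \eqref{mass}, the $l$-th term is at most
\begin{equation}\label{term}
\frac{\delta^l}{l!}\,a^{kl+l(l-1)/2}\sup\bigl|\mathcal W_{k+l}^{P^{(l)}}\bigr|,\qquad\delta:=\frac{R^{2\Re s+2}}{K(1-R^2)^{2g}\,\Im s}.
\end{equation}
By \eqref{apriori}, $\mathcal T_k^P$ is holomorphic in $(y,\tilde y,s)$.

We claim that $\mathcal T_k^P$ does not depend on $P$. Fix a Taylor coefficient in $(y,\tilde y)$ at $0$, of total order $L$. Let $\Phi$ be that coefficient of $|f(0)|^{2s+4gk}\prod_iF(y_i)F^*(\tilde y_i)$. It is a power of $|f(0)|$ times a polynomial in $q,\bar q$. Replacing $f$ by $B_zf$ multiplies $F(y)$ by $\prod_j(1-y/z_j)^{2g}(1-y\bar z_j)^{-2g}$, so the differentiation produces poles of order at most $L$ at $z_j=0$. For large $\Re s$, Lemma \ref{rot}(b) applies to each term of \eqref{hole}. It shows that $\E_P\Phi$ is the chosen coefficient of $\mathcal T_k^P$. By Lemma \ref{limits}(c), this coefficient is independent of $P$ for large $\Re s$, and hence for all $s$ in the quadrant. This proves the claim.

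Now put
\[
Y_k:=a^{k(k-1)/2}\sup_{P,P'\in\mathcal P}\ \sup_{y,\tilde y}\bigl|\mathcal W_k^P-\mathcal W_k^{P'}\bigr|.
\]
Subtract the series for $P$ and $P'$ and estimate as in \eqref{term}. This gives $Y_k\le\sum_{l\ge1}\delta^lY_{k+l}/l!$, and so
\[
\sup_kY_k\le(e^\delta-1)\sup_kY_k.
\]
The supremum is finite by \eqref{apriori}, and $e^\delta<2$ when $\Im s$ is large. So all $Y_k$ vanish for such $s$. By analyticity, $\mathcal W_k^P$ is independent of $P$ whenever $\Re s>0$.

The $j$-th Taylor coefficient of $F$ is $-2gq_j/j$ plus a polynomial in $q_1,\dots,q_{j-1}$. So products of Taylor coefficients of $F$ and $F^*$ span all polynomials $\Psi(q,\bar q)$. On $\cH$, the Borel--Carath\'eodory inequality gives $|q_j|\le2jR^{-j}\ln(M_R(f)/|f(0)|)$. Hence $\E_P[1_\cH|f(0)|^{2s}\Psi]$ is holomorphic in $\Re s>0$. It is independent of $P$ for large $\Re s$, and so for all these $s$.

The same inequality shows that each $q_j$ has an exponential moment under the finite measure $1_\cH|f(0)|^2\,dP$. Taking $\Re s=1$, we see that the Fourier transform of $(\rho,q_1,\dots,q_L)$ under this measure does not depend on $P$. So all $P\in\mathcal P$ agree on $\cH$. Letting $R\to0$ completes the proof, because $f(0)\ne0$.
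\end{proof}

\subsubsection{Proofs of Theorems \ref{main} and \ref{eom}}\label{mainpf}

Lemmas \ref{limits} and \ref{unique} show that $(f_n,A_n)$ converges in law and that \eqref{gibbs} holds. By Lemmas \ref{pos} and \ref{neg}, the variables $\prod_j|f_n(x_j)|^{2s_j}|A_n(x_j)|^{s_j}$ are bounded in $L^p$ for some $p>1$, locally uniformly in $(\balpha,\bx)$. With \eqref{gauss}, this gives
\[
a_n:=\cF_{1/2}(\balpha,\bx)\,\E\prod_j|f_n(x_j)|^{2s_j}|A_n(x_j)|^{s_j}\longrightarrow\cF_1(\balpha,\bx)\,\E\prod_j|f(x_j)|^{2s_j}.
\]
The same bounds give continuity and holomorphy of the limit.

Put $\zeta:=-\pi\mu e^{2bc}$, and define $N$ by $\zeta Kt_n^{-4g}=(N/(n+1))^{2-2g}$. Then $N\to\infty$ as $c\to\infty$, and \eqref{series} reads
\[
C(\balpha,\bx,c)=(-\pi\mu K)^{-\Sigma/b}\sum_{n\ge0}\zeta^nZ_n(0)\Bigl(\frac N{n+1}\Bigr)^{(2-2g)\Sigma/b}a_n.
\]
The ratio of the weight $\zeta^nZ_n(0)$ to its predecessor is $(N/n)^{2-2g}/(Kd_{n,1})$, and $Kd_{n,1}\to1$. So the series converges absolutely. Moreover, for each $\epsilon>0$ there is $\epsilon'>0$ such that, for large $N$, the normalized weight of any $n$ with $|n-N|\ge\epsilon N$ is at most $e^{-\epsilon'|n-N|}$. Dividing by $C(c)=\sum_n\zeta^nZ_n(0)$ gives \eqref{rep}.

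By \eqref{rep}, inserting $\phi(y)$ amounts to inserting $2b\ln|f(y)|-2\sum_j\alpha_jG_1(y,x_j)+\text{const}$ in the expectation. Applying $\frac1{2\pi}\nabla_y^2$ turns this into
\[
2b\sum_{z:\,f(z)=0}\delta_z(y)+2\sum_j\alpha_j\delta_{x_j}(y).
\]
By \eqref{gibbs} with $\Phi(y,f)=\prod_j|B_y(x_j)f(x_j)|^{2s_j}$ times a test function of $y$, the first sum contributes $-2b\mu\langle V_b(y)\bV\rangle$. \qed

\subsection{Conformal symmetry}

\subsubsection{Cancelling the boundary term}

On functions of $\rho$ and the $J_k$, define $\tau_0:=\partial/\partial\rho$ and $\tau_k:=k\,\partial/\partial J_k$ for $k\ne0$. On such functions,
\[
D_i=\sum_kz_i^k\tau_k,\qquad\bar D_i=\sum_k\bar z_i^{-k}\tau_k,\qquad v_m=\sum_kJ_{k+m}\tau_k.
\]
For $m\ge1$ put $\xi_m:=-v_{-m}-2hm\,\tau_m$.

\begin{lmm}\label{ward}
For every smooth compactly supported function $\Phi$ of $\rho,q_1,\dots,q_L$ and every $m\ge1$, the limit $f$ satisfies
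\begin{equation}\label{W}
\E\bigl[\bigl(\xi_m+g(q*q)_m+(1-g)(m-1)q_m\bigr)\Phi\bigr]=0.
\end{equation}
\end{lmm}

\begin{proof}
From \eqref{CS}, $H\rho=0$ and $Hp_k=|k|\,[((1-g)|k|+gn)p_k+g(p*p)_k]$. For $k\ne0$, the numbers $p_k$ and $\bar p_{-k}$ are $\eta_k$ and $\eta_k-\epsilon_kJ_k$ in some order. Hence $(H-\bar H)J_k=kT_k$, where
\[
T_k:=\epsilon_k\bigl[((1-g)|k|+gn)(2\eta_k-\epsilon_kJ_k)+g(2\,\eta*\eta-2\epsilon_k\,\eta*J+J*J)_k\bigr].
\]
Comparison with \eqref{Sk} gives
\begin{equation}\label{cancel}
T_k-2S_k+gnJ_k=-2(1-g)k\eta_k+(1-g)(|k|-2)J_k-\epsilon_kg(J*J)_k.
\end{equation}
By the chain rule,
\begin{align*}
(H-\bar H)(\eta_m\Phi)&=\eta_m\Bigl(\sum_{k,l}J_{k+l}\tau_k\tau_l+\sum_{k\ne0}T_k\tau_k\Bigr)\Phi+2m\sum_kp_{k+m}\tau_k\Phi+(H\eta_m)\Phi,\\
\cV_k(\eta_m\tau_k\Phi)&=m\,p_{k+m}\tau_k\Phi+\eta_m(v_k+S_k)\tau_k\Phi.
\end{align*}
Consider the combination
\[
(H-\bar H+gn\cV_0)(\eta_m\Phi)-2\sum_k\cV_k(\eta_m\tau_k\Phi)-2m\,\cV_m\Phi.
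\]
It has mean zero for every $n$, by Lemma \ref{ident}. By \eqref{cancel} it equals
\[
\eta_m\Psi-2(1-g)\eta_m\sum_{k\ne0}k\eta_k\tau_k\Phi+gm(\eta*\eta)_m\Phi-2m(\cV_m-gn\eta_m)\Phi,
\]
where $\Psi$ is a function of $\rho$ and $J$ alone. By \eqref{Sk}, no explicit $n$ remains in this expression. Let $n\to\infty$, which is justified by \eqref{cauchy}, and average over $\eta$ using Lemma \ref{limits}(a). Among the terms containing $\eta$, only $\eta_m\eta_{-m}$ has nonzero mean. We get
\[
\frac{2(1-g)m^2}g\,\E[\tau_{-m}\Phi]=2m\,\E\bigl[\bigl(v_m+g(J*J)_m-(1-g)(m-1)J_m\bigr)\Phi\bigr].
\]
Since $\bar J_k=-J_{-k}$ and $\bar\tau_k=\tau_{-k}$, the complex conjugate of this identity is \eqref{W}.
\end{proof}

\subsubsection{Proofs of Theorems \ref{global} and \ref{local}}\label{confpf}

We have $\xi_m\rho=-q_m$, $\xi_mq_k=kq_{k+m}$ and $\xi_m\bar q_k=kJ_{k-m}+2hm^2\delta_{km}$. By \eqref{logs}, this gives the following identity of power series in $x,\bar x$, in which the negative powers cancel:
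\begin{equation}\label{xi}
\xi_m|f(x)|^2=\Bigl(x^{1-m}\partial_x-\bar x^{m+1}\partial_{\bar x}-2hm\,\bar x^m+\sum_{0<l<m}q_l(x^{l-m}-\bar x^{m-l})\Bigr)|f(x)|^2.
\end{equation}

We first extend \eqref{W} to $\Phi=|f(0)|^{2s}\varphi(|f(x_1)|^2,\dots,|f(x_k)|^2)$, where $2\Re s>m-2$ and $\varphi$ is $C^1$ with polynomially bounded gradient. Replace $f(x_j)$ by the Taylor polynomial of degree $L$, so that $\Phi$ becomes a $C^1$ function of $\rho,q_1,\dots,q_L$. Multiply by cutoffs $\chi(\epsilon\rho)$ and $\chi(\epsilon'q)$, and mollify. The cutoff in $q$ can be removed by \eqref{cauchy}. After that, by \eqref{cauchy} and \eqref{xi}, all terms are bounded by
\[
C|f(0)|^{2\Re s-m}(1+M_r(f))^C
\]
for some $r<1$, uniformly in $\epsilon$ and $L$. This is integrable by Lemmas \ref{pos} and \ref{neg}. So we may let $\epsilon\to0$ and $L\to\infty$.

Take $m=1$ and $s=0$, and put $Y(x):=(1-|x|^2)^{2h}|f(x)|^2$. Then \eqref{xi} says that $\xi_1Y(x)=(\partial_x-\bar x^2\partial_{\bar x})Y(x)$. So for real $\varphi$, the function $\E\varphi(Y(x_1),\dots,Y(x_k))$ is annihilated by the real and imaginary parts of $\sum_j(\partial_{x_j}-\bar x_j^2\partial_{\bar x_j})$. These generate the automorphism group of $\D$, so the law of $Y$ is invariant. Since $|f|$ determines $f$ up to an independent uniform phase, $f$ is covariant as claimed. The covariance of \eqref{rep} follows, because $\cF_1$ is covariant with weights $\alpha_j^2$, and $\Delta_{\alpha_j}=\alpha_j^2+hs_j$. This proves Theorem \ref{global}.

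For Theorem \ref{local}, suppose first that all $\Re s_j>1$. Let $s:=2b\alpha$, and put
\[
\Phi:=|f(0)|^{2s}\prod_j|f(x_j)|^{2s_j},\qquad v:=\sum_j(\bar x_j^{m+1}\partial_{\bar x_j}-x_j^{1-m}\partial_{x_j}).
\]
By \eqref{W} and \eqref{xi},
\[
v\,\E\Phi=\E\Bigl[\Bigl(g(q*q)_m+2g(q*u)_m+((1-g)(m-1)-s)q_m-2hm\sum_js_j\bar x_j^m\Bigr)\Phi\Bigr].
\]
The geometric sums used in Lemma \ref{ident} give
\[
v\ln\cF_1\bigl((\alpha,\balpha),(0,\bx)\bigr)=g(u*u)_m-su_m-\sum_j\alpha_j^2\bigl((m-1)x_j^{-m}+(m+1)\bar x_j^m\bigr).
\]
Add the terms of $\mathcal D_m$ that contain $\Delta_{\alpha_j}=\alpha_j^2+hs_j$. We find that $\mathcal D_m$ acts by inserting $g(\hat q*\hat q)_m+((1-g)(m-1)-s)\hat q_m$, which is \eqref{desc}. After integration against a test function of $\bx$, both sides are holomorphic in $\Re s_j>-1$, by Lemma \ref{neg}. So the identity holds in that range.

For $\alpha=\frac1{2b}$ and $m=2$, the insertion \eqref{desc} is $b^2(\hat q_1^2-\hat q_2)$. By \eqref{rep}, $\partial_y^2$ at $y=0$ inserts $\hat q_1^2-\hat q_2$. This gives the BPZ equation. \qed

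\subsection{Exact formulas}

\subsubsection{Proof of Theorem \ref{exact}}\label{exactpf}

The one-point function follows from \eqref{rep}, \eqref{Un} and Theorem \ref{global}. For the two-point function, write $f_n(x)A_n(x)=f_n(0)\sum_k(-x)^kP_{(1^k)}(1/z)$. By \eqref{tilted} at $s+1$, with $(a)_k$ the rising factorial,
\[
\E\bigl[|f_n(0)|^{2s}|f_n(x)A_n(x)|^2\bigr]=U_n(s+1)\sum_{k=0}^n\|P_{(1^k)}\|_n^2\,\frac{(\frac{s+2}g-1)_k}{(\frac{s+1}g)_k}\,|x|^{2k}.
\]
By (J4), $\|P_{(1^k)}\|_n^2$ increases to $(1/g)_k/k!$. The left side tends to $(1-|x|^2)^{-1/g}\,\E[|f(0)|^{2s}|f(x)|^2]$, by Lemma \ref{limits}(a). Substituting in \eqref{rep} gives the formula. \qed

\subsubsection{Proof of Theorem \ref{ope}}\label{opepf}

Put $s:=s_1+s_2$. By conjugation we may assume that $\Im s>0$. Let $\Psi(f):=\prod_{j\ge3}|f(x_j)|^{2s_j}$, and take $R<\frac12\min_{j\ge3}|x_j|$. Then $\Psi(B_zf)=\psi(z,\bar z)\Psi(f)$ for $|z|\le R$, where $\psi$ is holomorphic near the closed bidisk of radius $R$ and $\psi(0,0)=\prod_{j\ge3}|x_j|^{2s_j}$. With $F$ as in Lemma \ref{unique}, define
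\begin{multline*}
\Lambda_k(z,\tilde z;x,\tilde x):=\prod_{i,j}(1-z_i\tilde z_j)^{-2g}\prod_{j=1}^k\frac{\psi(z_j,\tilde z_j)}{(1-x\tilde z_j)^{s_2}(1-\tilde xz_j)^{s_2}}\\
\times\E\Bigl[1_\cH\,\Psi\,|f(0)|^{2s+4gk}F(x)^{s_2/(2g)}F^*(\tilde x)^{s_2/(2g)}\prod_jF(z_j)F^*(\tilde z_j)\Bigr].
\end{multline*}
On $\cH$, $|\log F|\le C\ln(M_R(f)/|f(0)|)$ in $|x|\le R/2$. By Lemmas \ref{pos} and \ref{neg} and H\"older's inequality, $\Lambda_k$ is holomorphic for $|z_j|,|\tilde z_j|<R$ and $|x|,|\tilde x|<R/2$, and continuous up to the boundary. It is bounded there by $C'e^{Ck^2}$, where $C$ does not depend on $R$ or $s$. Fix $R$ so small that $(2R)^{2g}\le e^{-2C-3}$.

For $\Im s'>0$, let $\mathcal U(s')$ be $\sum_lK^{-l}\int_{\Gamma_R}\Lambda_l(z,\tilde z;0,0)\,\omega_{l,s}$ with $s$ replaced by $s'$ throughout. By \eqref{mass} it is holomorphic. By \eqref{hole} and Lemma \ref{rot}(b), it equals $\E[|f(0)|^{2s'}\Psi]$ when $\Re s'>-1$. This proves the first assertion.

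Again by \eqref{hole}, for $0<|x|<R/2$,
\[
\E\bigl[|f(0)|^{2s_1}|f(x)|^{2s_2}\Psi\bigr]=\sum_kK^{-k}\int_{(-\infty,\ln R]}\Lambda_k(z,\tilde z;x,\bar x)\prod_j\Bigl|1-\frac x{z_j}\Bigr|^{2s_2}\omega_{k,s}.
\]
For $|z_j|\ge2|x|$, continue the last factor as $(1-x/z_j)^{s_2}(1-\bar x/\tilde z_j)^{s_2}$. Apply Lemma \ref{rot}(a) with $r=2|x|$, keeping the variables below $\ln r$ fixed.

Suppose that $w$ variables now lie before $\Gamma_R$ and $l$ lie on it. For the first $w$, substitute $z_i=x\zeta_i$ and $\tilde z_i=\bar x\tilde\zeta_i$. This produces the factor $|x|^{E_w}$, where $E_w:=w(2s+2)+2gw(w-1)$, and the complex measure
\[
\varrho_w:=\prod_i|1-1/\zeta_i|^{2s_2}\,\omega_{w,s}\quad\text{on the path }(-\infty,\ln2]\cup[\ln2,\ln2+\ii\infty).
\]
This measure does not depend on $x$, and its total variation is at most $e^{C''w^2}$. By \eqref{factor}, the expectation equals $\sum_wK^{-w}|x|^{E_w}\mathcal G'_w(x,\bar x)$, where
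\begin{multline*}
\mathcal G'_w(x,\tilde x):=\int\varrho_w\sum_lK^{-l}\int_{\Gamma_R}\Lambda_{w+l}\bigl((x\zeta,z),(\tilde x\tilde\zeta,\tilde z);x,\tilde x\bigr)\prod_j\Bigl(1-\frac x{z_j}\Bigr)^{s_2}\Bigl(1-\frac{\tilde x}{\tilde z_j}\Bigr)^{s_2}\\
\times\prod_{i,j}\Bigl(1-\frac{x\zeta_i}{z_j}\Bigr)^{2g}\Bigl(1-\frac{\tilde x\tilde\zeta_i}{\tilde z_j}\Bigr)^{2g}\,\omega_{l,s+2gw}.
\end{multline*}
Since $|\zeta_i|,|\tilde\zeta_i|\le2$, this is holomorphic for $|x|,|\tilde x|<R/2$. By \eqref{mass} and the choice of $R$, the sum of the absolute values of its terms is $e^{O(1+w^2)}$. So the double series converges absolutely for small $x$, which also justifies the regrouping. At the origin,
\[
\mathcal G'_w(0,0)=\psi(0,0)^w\;\mathcal U(s+2gw)\int\varrho_w.
\]

It remains to compute $\int\varrho_w$. It is holomorphic in $(s_1,s_2,g)$ on the convex set where $\Re s_1,\Re s_2>-1$, $\Re g>0$ and $\Im s>2w|\Im g|$. Take $g$ real and so small that $\Re s+2g(w-1)<-1$ can be arranged. For such parameters, Lemma \ref{rot}(a) with $r=2$ and outer radius tending to infinity moves the vertical ray back to $[\ln2,\infty)$. The complex Selberg formula of Dotsenko--Fateev and Aomoto \cite{df,aomoto}, which holds under exactly these convergence conditions, then gives
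\[
\int\varrho_w=\frac1{w!}\int_{\C^w}\prod_i|\zeta_i|^{2s_1}|1-\zeta_i|^{2s_2}\prod_{i<j}|\zeta_i-\zeta_j|^{4g}\,d\nu^w=\frac{C_w(\alpha_1,\alpha_2)}{(-\pi\mu)^w}.
\]
By analytic continuation, the outer equality holds for our parameters. Finally multiply by the prefactor in \eqref{rep}, and use $4\alpha_1\alpha_2+E_w=2(\Delta_{\alpha+wb}-\Delta_{\alpha_1}-\Delta_{\alpha_2})$. \qed

\appendix
\refstepcounter{section}
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\subsection{Jack polynomial toolbox}\label{jack}

The following standard facts are from \cite[Chapter VI, especially \S10]{macdonald}, with Jack parameter $1/g$.
\begin{enumerate}
\item[(J1)] $P_\lambda$ is the monomial symmetric function of $\lambda$ plus lower terms in dominance order. In particular $P_{(1^k)}$ is the $k$-th elementary symmetric function. In $n$ variables, $P_{\lambda+(1^n)}=z_1\cdots z_nP_\lambda$, which extends the definition to signatures. Also $P_\lambda(1/z)=P_{(-\lambda_n,\dots,-\lambda_1)}(z)$.
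\item[(J2)] $P_\lambda$ is homogeneous, and $(H+g(n-1)\sum_iD_i)P_\lambda=\sum_i(\ell_i(\lambda)^2-\ell_i(0)^2)\,P_\lambda$.
\item[(J3)] $p_1P_\lambda=\sum_i\psi_i(\lambda)P_{\lambda+e_i}$ with all $\psi_i(\lambda)>0$. Here $e_i$ is the $i$-th unit vector, and the sum is over those $i$ for which $\lambda+e_i$ is a signature.
\item[(J4)] The mean of $\prod_{i<j}|z_i-z_j|^{2g}$ over the unit torus is $\Gamma(1+gn)/\Gamma(1+g)^n$. The $P_\lambda$ are orthogonal for $\|\cdot\|_n$. For partitions they are also orthogonal for $\|\cdot\|_\infty$, the $L^2$ norm obtained by making $p_1,p_2,\dots$ independent circular complex Gaussians with $\E|p_k|^2=k/g$. For a partition with at most $n$ parts,
\[
\|P_\lambda\|_n^2=\|P_\lambda\|_\infty^2\prod_{\square\in\lambda}\frac{gn+\ct(\square)}{gn+\ct(\square)+1-g}.
\]
As $g<1$, $\|P_\lambda\|_n$ increases to $\|P_\lambda\|_\infty$. A Gaussian computation gives $\|\prod_i(1-xz_i)^m\|_\infty^2=(1-|x|^2)^{-m^2/g}$ for real $m$.
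\item[(J5)] On $\D^n$, $\Pi(z)=\sum_\lambda P_\lambda(z)P_\lambda(\bar z)/\|P_\lambda\|_\infty^2$, summed over partitions.
\end{enumerate}

\subsection{Integration by parts}

\begin{lmm}\label{ibp}
Fix $n$, and let $\delta(z):=\min(1,\min_{i\ne j}|z_i-z_j|)$. Let $Y$ be a complex $C^1$ vector field on $\D^n\cap\{\delta>0\}$ with $|Y|=O(\delta^{-1})$ and $Y|z_i|^2=O((1-|z_i|)\delta^{-2})$ for each $i$. If $\operatorname{div}(w_nY)$ is integrable, then its integral is zero.
\end{lmm}

\begin{proof}
Since $|z_i-z_j|\le|1-z_i\bar z_j|$, we have
\[
w_n\le\prod_i(1-|z_i|^2)^{-g}\prod_{i<j}|z_i-z_j|^{2g}.
\]
The measure $(1-|z|^2)^{-g}d\nu$ gives mass $O(r^{2-g})$ to every disk of radius $r$, and $2-g>2-2g$. So $w_n\delta^{-2}$ is integrable.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
\chi_\epsilon:=\prod_i\chi\Bigl(\frac{1-|z_i|^2}\epsilon\Bigr)\prod_{i<j}\chi\Bigl(\frac{|z_i-z_j|}\epsilon\Bigr).
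\]
Then $\int\chi_\epsilon\operatorname{div}(w_nY)=-\int w_n\,Y\chi_\epsilon$. By the hypotheses, $Y\chi_\epsilon=O(\delta^{-2})$ uniformly in $\epsilon$, and it tends to zero pointwise. Dominated convergence completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{rot}}\label{rotpf}

(a) By continuity we may assume that $\Psi$ is holomorphic near the closed region. Fix distinct angles $\theta_j$. Two paths from $\ln r$ to $\ln R$ with strictly increasing real part are homotopic through such paths. During the homotopy, the ordered configurations $(\sigma_1,\dots,\sigma_k)$ sweep out a chain. On this chain, for $i<j$, either $|z_i|<|z_j|$ or $\sigma_i=\sigma_j$. Since the angles are distinct, $\Psi\,\omega_{k,s}$ is a holomorphic $k$-form in $\sigma$ near the chain, and hence closed. The lateral faces lie in the hyperplanes $\sigma_i=\sigma_{i+1}$, $\sigma_1=\ln r$ and $\sigma_k=\ln R$, on which such a form restricts to zero. By Stokes' theorem, the two paths give the same integral.

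By dominated convergence, we may therefore use the path through the points $\ln r$, $\ln r+\ii T$, $\ln R+\ii T$ and $\ln R$. Along it, $|\Psi\,\omega_{k,s}|\le C\prod_je^{-2\Im s\Im\sigma_j}|d\sigma_j|\,d\theta_j$. Letting $T\to\infty$ proves (a).

(b) Using \eqref{factor}, apply (a) to the variables that lie in $[\ln r,\ln R]$, with the others fixed. The configurations that have a variable on $(-\infty,\ln r]$ or on $\Gamma_r$ contribute $O(r^{2\Re s+2-L})$. Letting $r\to0$ proves (b). \qed

\end{document}
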